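\documentclass[11pt]{article}

\usepackage{latexsym,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{ppsn}[dfn]{Proposition}
\newtheorem{crlre}[dfn]{Corollary}
\newtheorem{rmrk}[dfn]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbg}{\mathbb{G}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\clp}{\mathcal{P}}
\newcommand{\bldr}{\mathbf{r}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\prf}{\noindent{\it Proof\/}: }
\def\qed{\mbox{}\hfill$\Box$\vspace{1ex}}

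\begin{document}

\title{Regularity and the frame bundle of a noncommutative manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Some of the known spectral triples on quantum groups and quantum spheres are
regular, and others satisfy the order one condition. We show that, in the
framework of Connes' axioms, these two properties together force the
infinitesimal geometry to be classical, whatever the algebra. For a real
spectral triple of dimension $n$ satisfying the axioms, with regularity and
absolute continuity in their strong forms, we construct a frame bundle with
structure group the ordinary group $O(n)$. We prove that $D$ is the Dirac
operator built from $n$ ordinary derivations and the ordinary Clifford algebra,
up to an approximately inner term with vanishing symbol. No commutativity is
assumed. Orientability is needed only to identify the rank of the frame bundle
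with $n$. For homogeneous spaces of compact quantum groups of Kac type it is not
needed at all, and the dimension is automatically an integer.
\end{abstract}
{\bf AMS Subject Classification No.:} 58B34, 46L87, 58B32, 46L37

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A compact spin manifold can be recovered from its algebra of smooth functions,
its Hilbert space of spinors and its Dirac operator. In \cite{C96} Connes listed
the operator theoretic properties of these data in a form that makes sense for
any algebra, and proposed the list as the definition of a noncommutative
manifold. He later proved that for commutative algebras it produces nothing but
manifolds (\cite{C13}). What it produces for other algebras is much less clear.
We will use the conditions in the following form.

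\begin{dfn}\label{def:geometry}\rm
Let $\cla\subseteq\cll(\clh)$ be a unital $*$-algebra closed under holomorphic
functional calculus, and let $M=\cla''$. Let $D$ be selfadjoint with compact
resolvent, and let $J$ be an antiunitary with $J^2=\pm1$ and $JD=\pm DJ$. Write
\[
\Lambda=(1+D^2)^{1/2},\qquad \cle=\bigcap_k Dom(\Lambda^k),\qquad
b^\circ=Jb^*J^{-1},
\]
and assume that $\cla\cle\subseteq\cle$. For a real number $n>0$, we call
$(\cla,\clh,D,J)$ a \textbf{real geometry of dimension $n$} if the following
hold.
\begin{enumerate}
\item \emph{Dimension.} The $k$th eigenvalue of $\Lambda^{-1}$ is $O(k^{-1/n})$.
We fix a generalized limit $\Lim$ as $s\downarrow n$ and put
$\oint T=\Lim\,(s-n)\Tr(T\Lambda^{-s})$ for $T\in\cll(\clh)$.
\item \emph{Order one.} $[a,b^\circ]=[[D,a],b^\circ]=0$ for $a,b\in\cla$. Thus
$\cle$ is a bimodule, with $\xi b=b^\circ\xi$.
\item \emph{Finiteness and absolute continuity.} The restriction $\tau$ of
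$\oint$ to $M$ is normal. The right module $\cle$ has an $\cla$-valued inner
product $(\cdot|\cdot)$ with a finite frame, and
$\langle\xi,\eta\rangle=\tau((\xi|\eta))$.
\item \emph{Regularity.} For every endomorphism of the right module $\cle$, all
iterated commutators with $\Lambda$ are bounded.
\end{enumerate}
The geometry is \textbf{orientable} if $n$ is an integer and there are finitely
many Hochschild $n$-cycles $\kappa_j$ of $\cla$ and elements $b_j\in\cla$ with
$\sum_j\pi(\kappa_j)b_j^\circ=\gamma$. Here
$\pi(a_0\otimes\cdots\otimes a_n)=a_0[D,a_1]\cdots[D,a_n]$, and $\gamma$ is the
grading, or $1$ in the odd case.

Let $N$ be the commutant of $M^\circ$. The geometry is \textbf{homogeneous} if a
compact quantum group $\bbg$ of Kac type has a unitary representation $U$ on
$\clh$, commuting with $D$, with the following properties. The map
$T\mapsto U(T\otimes1)U^*$ restricts to an action on $N$ and to an ergodic
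action on $M$, and the algebra $\cla_0$ of $\bbg$-finite elements of $M$ is a
dense subalgebra of $\cla$ for the norm $\|a\|+\|[D,a]\|$.
\end{dfn}

For a suitable choice of limits, $\oint T$ is a constant multiple of the Dixmier
trace of $T\Lambda^{-n}$ (\cite{CPS}). Poincar\'e duality is not assumed. Two of
the conditions are stronger than in \cite{C96}. First, regularity is required of
all module endomorphisms. This is the strong regularity of \cite{C13}, and it is
automatic under the spin$^c$ condition of \cite{LRV}. Second, absolute
continuity is required on $M$ and not only on $\cla$. Both hold for spin
manifolds, for their products with finite spectral triples, and for the toric
deformations of Connes and Landi (\cite{CL}). In the homogeneous case normality
is automatic, because $a\mapsto\Tr(a\Lambda^{-s})$ is a multiple of the
invariant state for each $s$.

Quantum groups were the natural place to look for examples of a new kind. Their
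differential calculi carry a braiding that is not a symmetry (\cite{W}), and one
expected Dirac operators built on correspondingly deformed Clifford algebras.
Two families of spectral triples were found. The first began with the triple of
Chakraborty and Pal on $SU_q(2)$ (\cite{CP03}), analysed by Connes in
\cite{C04}. Its analogue on the spheres $S_q^{2\ell+1}$ (\cite{CP08}) was shown
by Pal and Sundar to be regular with simple dimension spectrum (\cite{PS}). The
isospectral operators of \cite{DLSSV} and \cite{NT10} are of the same kind.
Where a real structure is known in this family, the order one condition holds
only modulo infinitesimals (\cite{DLSSV}). The second family comes from the
$q$-deformed calculi. Its basic member, the triple of D\c{a}browski and Sitarz
(\cite{DS}), satisfies the order one condition exactly but is not regular
(\cite{NT05}).

These particular algebras also have no faithful trace. That leaves open the
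possibility that some other algebra carries a quantum differential structure
obeying all the conditions. It might come from a quantum group of Kac type, for
instance, or from a subfactor associated with a root of unity. Hawkins found
strong restrictions on formal deformations of a manifold (\cite{Ha}), and
\'Ca\'ci\'c extended Connes' theorem to almost commutative triples and to toric
deformations (\cite{Ca12}, \cite{Ca15}). These results all start from a
commutative algebra. In work on Levi-Civita connections such as \cite{BGM}, a
symmetric flip on one-forms is obtained from additional hypotheses. We know of
no earlier result that derives such a structure from the axioms for a general
algebra.

The purpose of this article is to prove that there is no such quantum
differential structure. Theorem~\ref{thm:main} says that for an orientable real
geometry, $M$ is the fixed point algebra of a free action of $O(n)$ on a finite
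von Neumann algebra $\clp$, and there are $*$-derivations
$X_1,\ldots,X_n:\cla\to\clp$ with
\[
[D,a]=-i\sum_{j=1}^nX_j(a)\otimes\gamma_j+d_0(a),\qquad
\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}.
\]
The derivation $d_0$ is approximately inner and does not contribute to the
symbol of $D$. It cannot be left out, since the finite part of an almost
commutative triple is of this form. For a manifold, $\clp$ is the algebra of
bounded measurable functions on the orthonormal frame bundle. The same
conclusion holds for homogeneous geometries. If neither orientability nor
homogeneity is assumed, one still gets classical frame bundles and Clifford
algebras, of ranks at most $n$.

The proof rests on an integration by parts under the residue $\oint$. Applied to
first order operators, it shows that they have bimodule symbols modulo
approximately inner ones. Comparing left and right symbols then gives a unitary
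braiding $\sigma$ of the cotangent bimodule. Applied once more, it shows that
the fourth moment of the gradient is a positive multiple of $1+\sigma+g^*g$,
where $g$ is the metric. The fourth moment is selfadjoint, so $\sigma^2=1$.

Several ingredients are known. Left and right symbols of first order operators
are due to Dubois-Violette and Masson (\cite{DM}); for the relation between
bimodule connections and braidings see \cite{BM}. Derivations into Hilbert
bimodules were studied by Cipriani and Sauvageot (\cite{CS}), and the use of
$\oint$ as a hypertrace goes back to \cite{C89}. Our bound on the rank is
analogous to Hino's bound for the martingale dimension of a fractal
(\cite{Hi}). Its integrality comes from the antisymmetrizer argument of
Doplicher, Haag and Roberts (\cite{DHR}).

The paper is arranged as follows. Section~2 contains the facts we need on
pseudodifferential operators and on bimodules. In section~3 we extend the
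calculus of $D$ to all tensor powers of $\cle$ and define the cotangent
bimodule. In section~4 we construct the braiding, show that it is a symmetry,
derive the Clifford relations and build the frame bundle. The rank is computed
in the last subsection.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Pseudodifferential operators}
We recall the calculus of \cite[Appendix~B]{CM}; see also \cite{Hg}. Let
$\Delta\geq1$ be selfadjoint with compact resolvent and let
$\Lambda=\Delta^{1/2}$. The algebra $OP^0$ consists of the operators on
$\bigcap_kDom(\Lambda^k)$ that are bounded together with all their iterated
commutators with $\Lambda$. One puts $OP^t=\Lambda^tOP^0$. These classes are
closed under adjoints, and $OP^tOP^u\subseteq OP^{t+u}$. An operator is in
$OP^t$ if and only if, for each $k\geq0$, its $k$-fold commutator with $\Delta$
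has order at most $t+k$ on the Sobolev scale of $\Lambda$. For $T\in OP^t$ one
has
\be\label{eq:expansion}
[\Delta,T]\in OP^{t+1},\qquad
[\Lambda^{-s},T]+\tfrac s2\,\Lambda^{-s-2}[\Delta,T]\in OP^{t-s-2}.
\ee
All such statements involving $s$ hold locally uniformly in $s$. Operators
between two spaces $(\clh_1,\Delta_1)$ and $(\clh_2,\Delta_2)$ are regarded as
operators on the direct sum, equipped with $\Delta_1\oplus\Delta_2$.

\begin{lmma}\label{lem:op}
\begin{enumerate}
\item If $B\in OP^1$ is symmetric and $\Delta+B\geq1$, then $\Delta+B$ has the
same smooth vectors and the same classes $OP^t$ as $\Delta$, and
$(\Delta+B)^{-s/2}-\Lambda^{-s}\in OP^{-s-1}$.
\item If $p\in OP^0$ is a projection, then the inclusion of $(p\clh,p\Delta p)$
in $(\clh,\Delta)$ is in $OP^0$.
\item If $A\in OP^0$, then $\Lambda[e^{-t\Delta},A]\to0$ strongly as
$t\downarrow0$.
\end{enumerate}
\end{lmma}
\prf
(1) Since $(\Delta+B)^k-\Delta^k\in OP^{2k-1}$, the two Sobolev scales coincide.
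The iterated commutators of the identity map from $(\clh,\Delta)$ to
$(\clh,\Delta+B)$ are $B_1=B$ and $B_{k+1}=[\Delta,B_k]+BB_k\in OP^{k+1}$. So
this map is in $OP^0$, and the assertions follow.

(2) Apply (1) to $p\Delta p+(1-p)\Delta(1-p)$.

(3) For a Schwartz function $f$, Fourier inversion gives
$\|[f(\sqrt t\Lambda),A]\|=O(\sqrt t)$. Hence
$\Lambda[e^{-t\Delta},A]=[\Lambda e^{-t\Delta},A]-[\Lambda,A]e^{-t\Delta}$ is
uniformly bounded. It tends to zero on smooth vectors.
\qed

\subsection{Bimodules}\label{sec:bimodules}
From now on we fix a real geometry of dimension $n$. The functional $\oint$ is
positive and vanishes on compact operators. By (\ref{eq:expansion}) it satisfies
$\oint AT=\oint TA$ for $A\in OP^0$ and $T$ bounded. So $\tau$ is a normal trace
on $M$, and it is faithful by condition~3.

By a \textbf{smooth bimodule} we mean a dense $\cla$-subbimodule $X$ of a Hilbert
$M$-bimodule $L_2X$ with the following two properties. For $x\in X$, the maps
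$L_x:b\mapsto xb$ and $R_x:a\mapsto ax$ extend to bounded operators
$L_2(M,\tau)\to L_2X$ whose adjoints send $X$ into $\cla$. Also, there are finite
families in $X$, a right frame $(e_i)$ and a left frame $(u_j)$, with
\[
\sum_iL_{e_i}L_{e_i}^*=1=\sum_jR_{u_j}R_{u_j}^*.
\]
The right and left inner products are $(x|y)=L_x^*y$ and $(x|y)_L=R_y^*x$.
Conjugates and tensor products over $\cla$ of smooth bimodules are smooth.
Condition~3 says that $\cle$ is smooth, with $(\xi|\eta)_L=(J\xi|J\eta)$, and $J$
identifies $\cle$ with its conjugate. The only smooth bimodules we need are the
\textbf{tensor powers} $\cle^{\otimes k}$, $k\geq0$, where
$\cle^{\otimes0}=\cla$.

The frames show that the left bounded and the right bounded vectors of $L_2X$
form the same space $X_M=XM=MX$. A \textbf{measurable bimodule} is the range in
some $X_M$ of an orthogonal projection commuting with both actions of $M$.
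Measurable bimodules have frames and are closed under $\otimes_M$. A
\textbf{morphism} is an $M$-bimodule map. Again by the frames, a left or right
$\cla$-linear map from $X$ to a measurable bimodule $Y$ extends to a bounded
$M$-linear operator on the Hilbert spaces. The right linear maps form the
measurable bimodule $Y\otimes\overline X$.

We give a measurable bimodule $Y$ the \textbf{weak topology} defined by the
functionals $\langle y,\cdot\rangle$, $y\in Y$. Left or right linear maps are
weakly continuous. A derivation $\delta:\cla\to Y$ is \textbf{approximately
inner} if there is a net $y_\alpha\in Y$ such that
$y_\alpha a-ay_\alpha\to\delta(a)$ weakly for every $a\in\cla$.

\paragraph{Notations.}
Scalar products are linear in the second variable. The letters $e_i$ and $u_j$
always denote right and left frames of the bimodule at hand. We write $L_x$ also
for the map $y\mapsto x\otimes y$, and $R_x$ for $y\mapsto y\otimes x$. In
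particular $L_a$ and $R_a$ are the two actions of $a\in M$.

We denote by $W$ the algebra of endomorphisms of the right module $\cle$. As a
bimodule it is $\cle\otimes\overline\cle\cong\cle^{\otimes2}$, and $W_M=N$. Its
scalar product is $\tau_W(w^*w')$, where
$\tau_W(w)=\sum_i\langle e_i,we_i\rangle$ is a trace. Finally,
$g:W\otimes W\to\cla$ is the bimodule map $g(w\otimes w')=(w^*|w')$, so that
$gL_w=L_{w^*}^*$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cotangent bimodule}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The Laplacian}
We first transfer $D^2$ from spinors to functions. Let $(e_i)$ be a right frame
of $\cle$ and put $z=\sum_i(e_i|e_i)_L\in\cla$. For a manifold, this is the rank
of the spinor bundle.

\begin{lmma}
The element $z$ is central and invertible.
\end{lmma}
\prf
One has $\tau(az)=\tau_W(a)$, and $\tau_W$ is a trace. So $z$ is central. Let $p$
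be a nonzero central projection of $M$. From $pe_i=\sum_j(pe_i|u_j)_Lu_j$ and the
Cauchy--Schwarz inequality we get $\|L_{pe_i}\|^2\leq C\|pz\|$, with $C$
independent of $p$. As $\sum_iL_{pe_i}L_{pe_i}^*=p$ has norm one, $\|pz\|$ is
bounded below.
\qed

Define a derivation $d:\cla\to W$ and an operator $\Delta$ on $L_2M$ by
\[
da=i\,z^{-1/4}[D,a]z^{-1/4},\qquad \Delta=1+d^*d.
\]
Since $d(a^*)=(da)^*$, the operator $\Delta$ commutes with the involution of
$L_2M$. We equip each tensor power $X$ with
$\Delta_X=\sum_iL_{e_i}\Delta L_{e_i}^*$, and write $\Lambda$ for the square root
of any of these operators.

\begin{ppsn}\label{pro:calculus}
The space of smooth vectors of $\Delta_X$ is $X$. Every left or right linear map
between tensor powers is in $OP^0$, and $d\in OP^1$. On $\cle$, the operators
$\Delta_\cle$ and $1+D^2$ differ by an element of $OP^1$.
\end{ppsn}
\prf
Equip $\clh$ with $1+D^2$ for the moment. Put $\xi_i=z^{-1/2}e_i$. Then
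$v=(R_{\xi_i})_i$ is an isometry from $L_2M$ into a finite sum of copies of
$\clh$. The entries of $vv^*$ are left linear endomorphisms of $\cle$, and these
are in $OP^0$ by regularity and conjugation by $J$. Let $\Delta'=v^*(1+D^2)v$. By
lemma~\ref{lem:op}, its space of smooth vectors is $\cla$, and $v\in OP^0$ with
respect to it. Hence $R_\xi=\sum_i(R_\xi R_{\xi_i}^*)R_{\xi_i}\in OP^0$ for all
$\xi\in\cle$.

The map $d_k:a\mapsto(da)e_k$ equals $iDR_{\xi_k}$ modulo $OP^0$. Therefore
$\Delta=1+\sum_kd_k^*d_k$ equals $\Delta'$ modulo $OP^1$, and we may replace
$\Delta'$ by $\Delta$. Conjugating by $J$ and by the involution, we get
$L_\xi\in OP^0$ as well. It follows that the operators $L_a$, $R_a$ and
$L_\eta^*R_\xi$ on $L_2M$ are in $OP^0$.

Now let $X$ be any tensor power, with right frame $(e_i)$. Applying
lemma~\ref{lem:op} to the projection $(L_{e_i}^*L_{e_j})_{i,j}$, we see that the
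smooth vectors form $X$ and that $L_x\in OP^0$ for $x\in X$. The map
$L_y^*R_x:a\mapsto(y|ax)$ is a sum of products of the operators just listed. So
$R_x=\sum_iL_{e_i}L_{e_i}^*R_x\in OP^0$. A right linear map $T$ equals
$\sum_iL_{Te_i}L_{e_i}^*$, and there is a similar formula for left linear maps.
So all these maps are in $OP^0$. The same formula shows that the identity map
from $(\clh,\Delta_\cle)$ to $(\clh,1+D^2)$ is in $OP^0$, which gives the last
assertion. Finally $da=\sum_kd_k(a)\otimes\overline{e_k}$, so $d\in OP^1$.
\qed

The Leibniz rule, its adjoint, and conjugation by the involution give
\be\label{eq:leibniz}
[d,L_a]=L_{da},\qquad [d^*,L_a]=-gL_{da},\qquad [d^*,R_a]=-gR_{da}.
\ee
The last equation can be rewritten as
\be\label{eq:div}
d^*L_w+L_{w^*}^*d=L_{d^*w},\qquad w\in W.
\ee
Consequently
\be\label{eq:laplace}
[\Delta,L_a]-2d^*L_{da}\in OP^0,\qquad
[\Lambda^{-s},L_a]+s\Lambda^{-s-2}d^*L_{da}\in OP^{-s-2}.
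\ee

\subsection{The integral}
For each tensor power $X$, the eigenvalues of $\Lambda^{-1}$ on $L_2X$ are again
$O(k^{-1/n})$. We define $\oint$ on $\cll(L_2X)$ by the same formula as before. By
proposition~\ref{pro:calculus} and lemma~\ref{lem:op}, this does not change
$\oint$ on $\clh$. One has $\oint AT=\oint TA$ for $A:X\to Y$ in $OP^0$ and
$T:L_2Y\to L_2X$ bounded.

\begin{lmma}\label{lem:integral}
\begin{enumerate}
\item There is a positive invertible element $h$ in the centre of $M$ such that
$\oint T=\sum_i\langle e_i,(Te_i)h\rangle$ for every right linear operator $T$ on
$X_M$.
\item For every bounded $T:L_2X\to L_2Y$ there is a unique right linear
$E(T):X_M\to Y_M$ such that $\oint SE(T)=\oint ST$ for all right linear
$S:Y_M\to X_M$. The map $E$ preserves adjoints and positivity, vanishes on
compact operators, and commutes with composition on either side by right linear
maps.
\item The same holds with left and right interchanged, giving a map $E'$. If $T$
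commutes with all $L_a$ and $R_a$, $a\in\cla$, modulo compact operators, then
$E(T)=E'(T)$, and this is a morphism.
\end{enumerate}
\end{lmma}
\prf
For positive $a\in M$, acting on $L_2M$ by $L_a$, the trace property gives
\[
\oint L_a=\oint a\sum_iR_{\xi_i}R_{\xi_i}^*\leq C\tau(a),\qquad
\tau(a)=\oint L_a\sum_jR_{u_j}^*R_{u_j}\leq C\oint L_a.
\]
Here we used that each sum commutes with the action of $a$. So
$\oint L_a=\tau(ha)$ with $h$ bounded and invertible. This functional is a trace
on $\cla$, so $h$ is central. Part~(1) now follows from
$\oint T=\sum_i\oint L_{e_i}^*TL_{e_i}$.

Thus $\oint$ is a faithful normal trace on the von Neumann algebra of right
linear operators on $L_2X\oplus L_2Y$. Each element $S$ of this algebra is a
bounded $*$-strong limit of right linear operators in $OP^0$. By normality and
the Cauchy--Schwarz inequality, $\oint ST=\oint TS$ for all bounded $T$. For
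$T\geq0$, the functional $S\mapsto\oint ST$ is therefore positive and dominated by
$\|T\|\oint$. Let $E(T)$ be its Radon--Nikodym derivative. This proves~(2).

As $\Delta$ commutes with the involution, $\oint R_a=\oint L_a$ on $L_2M$, and the
argument applies equally to left linear operators. For $T$ as in (3), both $E(T)$
and $E'(T)$ are morphisms. So is their difference $S$, and
$\oint S^*S=\oint S^*T-\oint S^*T=0$.
\qed

The next lemma is the integration by parts on which the paper depends.

\begin{lmma}\label{lem:parts}
Let $F_s:X\to Y$ be a finite sum of operators $A\Lambda^{-s}B$ with $A\in OP^t$
and $B\in OP^{1-t}$ for some $t$. Suppose that for each $a\in\cla$,
\[
[F_s,L_a]-\Theta_s(a)\Lambda^{-s}\in OP^{-s-1},
\]
where $\Theta_s(a)$ is a polynomial in $s$ with coefficients in $OP^0$. Then
$a\mapsto E(\Theta_n(a))$ is an approximately inner derivation into
$Y_M\otimes\overline X$.
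\end{lmma}
\prf
Consider the space of all maps $\phi:\cla\to Y_M\otimes\overline X$ with the
topology of pointwise weak convergence. By lemma~\ref{lem:integral}(1), its
continuous functionals are the finite sums $\phi\mapsto\sum_k\oint S_k\phi(a_k)$,
with $S_k:Y_M\to X_M$ right linear. Such a functional kills the inner derivations
exactly when $\sum_k[S_k,L_{a_k}]=0$. By the Hahn--Banach theorem it is enough to
show that in this case $\sum_k\oint S_k\Theta_n(a_k)=0$.

Since $[F_s,L_a]\in OP^{-s}$, the function $\sum_k\Tr(S_k[F_s,L_{a_k}])$ is
holomorphic for $\mathrm{Re}\,s>n$. For $\mathrm{Re}\,s>n+1$ the operator $F_s$ is
itself of trace class, and the function vanishes by cyclicity of the trace. So it
vanishes identically. Multiply it by $s-n$ and apply $\Lim$. The terms in
$OP^{-s-1}$ stay bounded in trace norm and contribute nothing.
\qed

\subsection{First order operators}
Let $X$ be a tensor power and $Y$ a measurable bimodule. A linear map $P:X\to Y$
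is \textbf{of first order} if $[[P,L_a],R_b]=0$ for all $a,b\in\cla$. Then
$a\mapsto[P,L_a]$ is a derivation into the right linear maps, and
$a\mapsto[P,R_a]$ is a derivation into the left linear maps. We write $P\sim P'$
if $P-P'$ is a pointwise weak limit of sums of a left linear and a right linear
map. This relation is preserved by composing with a morphism on the left.

\begin{lmma}\label{lem:sim}
For a first order operator $P$, the following are equivalent:
\begin{enumerate}
\item $P\sim0$,
\item $a\mapsto[P,L_a]$ is approximately inner,
\item $a\mapsto[P,R_a]$ is approximately inner.
\end{enumerate}
\end{lmma}
\prf
Clearly (1) implies (2). Conversely, let $S_\alpha$ be right linear with
$[P-S_\alpha,L_a]\to0$ for all $a$. Define left linear maps by
$T_\alpha x=\sum_j(x|u_j)_L(P-S_\alpha)u_j$. Then
\[
(P-S_\alpha-T_\alpha)x=\sum_j[P-S_\alpha,L_{(x|u_j)_L}]u_j\longrightarrow0.
\]
The equivalence of (1) and (3) follows by symmetry.
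\qed

On each tensor power we have the two Grassmann connections
\[
\nabla^L=\sum_jR_{u_j}dR_{u_j}^*:X\to W\otimes X,\qquad
\nabla^R=\sum_iL_{e_i}dL_{e_i}^*:X\to X\otimes W.
\]
They are in $OP^1$ and satisfy $[\nabla^L,L_a]=L_{da}$ and
$[\nabla^R,R_a]=R_{da}$. In particular they are of first order. On $\cla$ we use
the frame $\{1\}$, so that both equal $d$. For a right linear map $T$ between
tensor powers,
\be\label{eq:commute}
\nabla^RT-(T\otimes1)\nabla^R\ \mbox{ is right linear, and hence in }OP^0.
\ee

For first order operators $P:X\to Y$ and $P':X\to Y'$ in $OP^1$, put
\[
C(P,P')=nE(P\Lambda^{-2}P'^*):Y'_M\to Y_M.
\]
By lemma~\ref{lem:integral}, this is a morphism, $C(P,P')^*=C(P',P)$, and one may
use $E'$ in place of $E$.

\begin{ppsn}\label{pro:symbol}
Every first order operator $P\in OP^1$ between tensor powers satisfies
\[
P\sim C(P,\nabla^L)\nabla^L,\qquad P\sim C(P,\nabla^R)\nabla^R.
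\]
\end{ppsn}
\prf
Take $F_s=P\sum_jR_{u_j}\Lambda^{-s}R_{u_j}^*$. The operators $R_{u_j}$ and their
adjoints commute with $L_a$ and $L_{da}$. By (\ref{eq:laplace}),
lemma~\ref{lem:parts} applies with
\[
\Theta_s(a)=[P,L_a]-sP\Lambda^{-2}(\nabla^L)^*L_{da}.
\]
Since $E(\Theta_n(a))=[P-C(P,\nabla^L)\nabla^L,L_a]$, lemma~\ref{lem:sim} gives the
first relation. The second is its mirror image. It involves the same $C$, by
lemma~\ref{lem:integral}(3).
\qed

\subsection{The bimodule $V$}
Consider the morphisms $T:W_M\to W_M$ for which $Td$ is approximately inner. They
form a weakly closed left ideal in the von Neumann algebra of morphisms of $W_M$.
This ideal is generated by a projection, which we write as $1-\Pi$. We call
\[
V=\Pi W_M
\]
the \textbf{cotangent bimodule}, and put $\partial=\Pi d$. Since $d$ commutes with
the involution, $V^*=V$. The derivation $d-\partial$ is approximately inner. So
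the operators
\[
\partial^L=(\Pi\otimes1)\nabla^L:X\to V\otimes X,\qquad
\partial^R=(1\otimes\Pi)\nabla^R:X\to X\otimes V
\]
satisfy $\partial^L\sim\nabla^L$ and $\partial^R\sim\nabla^R$.

\begin{lmma}\label{lem:unique}
Let $T:V\otimes X\to Y$ be a morphism. If $T\partial^L\sim0$, or equivalently if
$a\mapsto TL_{\partial a}$ is approximately inner, then $T=0$. The same holds for
$\partial^R$.
\end{lmma}
\prf
The map $T':w\mapsto TL_{\Pi w}$ is a morphism $W_M\to Y\otimes\overline X$, and
$T'^*T'd$ is approximately inner. Hence $T'^*T'\Pi=0$, and so $T=0$.
\qed

\begin{lmma}\label{lem:G}
The morphism $G=C(d,d)$ satisfies $G\Pi=\Pi$ and $G\geq\Pi$. For $a\in M$ one has
$\oint L_aG=n\tau(ha)$.
\end{lmma}
\prf
By proposition~\ref{pro:symbol}, $(1-G)d$ is approximately inner, so $G\Pi=\Pi$.
As $G\geq0$, we get $G-\Pi=(1-\Pi)G(1-\Pi)\geq0$. For $a\in\cla$,
\[
\oint L_aG=n\oint\Lambda^{-1}d^*L_ad\Lambda^{-1}=n\tau(ha),
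\]
because the last integrand equals $L_a$ modulo compact operators. Both ends of
the equation are normal in $a$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The frame bundle}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The braiding}
For a tensor power $X$, let $\sigma_X:V\otimes X\to X\otimes V$ be the restriction
of $(1\otimes\Pi)C(\nabla^R,\nabla^L)$.

\begin{ppsn}\label{pro:braiding}
\begin{enumerate}
\item The morphism $\sigma_X$ is unitary, and it is the only morphism with
$\partial^R\sim\sigma_X\partial^L$. In particular $\sigma_\cla=1$.
\item One has $\sigma_{X\otimes Y}=(1\otimes\sigma_Y)(\sigma_X\otimes1)$.
\item For every morphism $T:X_M\to Y_M$ one has
$(T\otimes1)\sigma_X=\sigma_Y(1\otimes T)$.
\end{enumerate}
\end{ppsn}
\prf
(1) Proposition~\ref{pro:symbol} gives $\partial^R\sim\sigma_X\partial^L$ and
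$\partial^L\sim\sigma_X^*\partial^R$. By lemma~\ref{lem:unique}, $\sigma_X$ is
unique and $\sigma_X^*\sigma_X=1=\sigma_X\sigma_X^*$.

(2) The formula $P(x\otimes y)=\partial^Rx\otimes y+x\otimes\partial^Ly$ defines a
first order operator $X\otimes Y\to X\otimes V\otimes Y$. One has
$[P,L_a]=[\partial^R,L_a]\otimes1$ and $[P,R_a]=1\otimes[\partial^L,R_a]$. By (1)
and lemma~\ref{lem:sim},
\[
(\sigma_X\otimes1)\partial^L\sim P\sim(1\otimes\sigma_Y^*)\partial^R
\qquad\mbox{on }X\otimes Y.
\]
Now use uniqueness.

(3) If $T$ maps $X$ into $Y$, then $\partial^RT\sim(T\otimes1)\partial^R$ by
(\ref{eq:commute}), and similarly $\partial^LT\sim(1\otimes T)\partial^L$. The
claim then follows from lemma~\ref{lem:unique}. A general morphism factors as
$(1\otimes\mathrm{ev})(\eta\otimes1)$, where
$\mathrm{ev}:\overline X\otimes X\to\cla$ is the inner product and
$\eta:M\to Y_M\otimes\overline X$ is a morphism. In view of (2), it remains to
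prove that
\be\label{eq:central}
\sigma_X(v\otimes\eta)=\eta\otimes v
\ee
for every tensor power $X$, every $v\in V$ and every $\eta\in X_M$ commuting with
$M$.

Put $\eta_t=e^{-t\Delta_X}\eta\in X$. Then
\[
\partial^R(a\eta_t-\eta_ta)=[\partial^R,L_a]\eta_t-\eta_t\otimes\partial a
+a(\partial^R\eta_t)-(\partial^R\eta_t)a.
\]
The left side is $\partial^R[L_a-R_a,e^{-t\Delta_X}]\eta$, which tends to zero by
lemma~\ref{lem:op}(3). So $a\mapsto[\partial^R,L_a]\eta-\eta\otimes\partial a$ is
approximately inner. By (1), and because $\eta$ commutes with $M$, the derivation
$a\mapsto[\partial^R,L_a]\eta-\sigma_X(\partial a\otimes\eta)$ is approximately
inner too. Lemma~\ref{lem:unique}, applied to the difference, gives
(\ref{eq:central}).
\qed

By (3), $\sigma_X$ restricts to every measurable subbimodule of $X_M$, and
properties (2) and (3) persist. We write $\sigma=\sigma_V$. Taking $T=\sigma$ in
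(3) gives the braid relation for $\sigma$. Equation~(\ref{eq:central}) with
$X=\cla$ shows that the left and right actions of the centre of $M$ on $V$ agree.

Let $g_V$ be the restriction of $g$ to $V\otimes V$. If $(f_i)$ is a right frame
of $V$, then $(f_i^*)$ is a left frame and $g_V^*(1)=\sum_if_i\otimes f_i^*$. Hence
\be\label{eq:zigzag}
(g_V\otimes1)(1\otimes g_V^*)=1=(1\otimes g_V)(g_V^*\otimes1).
\ee

\begin{lmma}\label{lem:twist}
One has $g_V\sigma=g_V$.
\end{lmma}
\prf
By (\ref{eq:leibniz}), the operator $d^*+g\nabla^L$ on $W$ is left linear and
$d^*+g\nabla^R$ is right linear. Therefore
$g\partial^L\sim g\partial^R\sim g\sigma_W\partial^L$, and lemma~\ref{lem:unique}
applies.
\qed

\subsection{The fourth moment}
Let $Q=\nabla^Rd:\cla\to W\otimes W$ be the Hessian. It is in $OP^2$. Put
\[
G_2=n(n+2)E(Q\Lambda^{-4}Q^*).
\]
For a manifold, $G$ and $G_2$ are the normalized second and fourth moments of the
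uniform measure on the unit cotangent sphere.

\begin{ppsn}\label{pro:symmetric}
The compression of $G_2$ to $V\otimes V$ is $1+\sigma+g_V^*g_V$. Consequently
$\sigma^2=1$.
\end{ppsn}
\prf
Apply (\ref{eq:commute}) to $L_w:\cla\to W$ and to its adjoint. This gives
\be\label{eq:Lw}
\nabla^RL_w-L_wd\in OP^0,\qquad dL_w^*-L_w^*\nabla^R\in OP^0.
\ee
Let $\phi(a)=[\nabla^L+\nabla^R,L_a]$, a right linear map from $W$ to
$W\otimes W$. The first relation in (\ref{eq:Lw}) and the adjoint of the second
show that
\[
[Q,L_a]-\phi(a)d\in OP^0,\qquad d^*L_wd^*-Q^*L_w\in OP^1.
\]
Take $F_s=Q\Lambda^{-s-2}d^*:W\to W\otimes W$ and commute $L_a$ through its three
factors. By these relations, (\ref{eq:leibniz}) and (\ref{eq:laplace}),
lemma~\ref{lem:parts} applies with
\[
\Theta_s(a)=\phi(a)\,d\Lambda^{-2}d^*-(s+2)Q\Lambda^{-4}Q^*L_{da}
-Q\Lambda^{-2}gL_{da}.
\]
Write $m=nE(Q\Lambda^{-2})$. Both $m$ and $G_2$ are morphisms, and we find that
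\[
a\mapsto\phi(a)G-(G_2+mg)L_{da}
\]
is approximately inner. Modulo approximately inner derivations we may replace
$\phi(a)$ by $(1+\sigma_W)L_{\partial a}$ and $L_{da}$ by $L_{\partial a}$. By
lemma~\ref{lem:unique},
\[
(1+\sigma_W)(1\otimes G)=G_2+mg\qquad\mbox{on }V\otimes W.
\]

It remains to compute $m$. By (\ref{eq:Lw}) and (\ref{eq:div}), modulo $OP^1$ we
have $L_w^*Q\equiv dL_w^*d\equiv-dd^*L_{w^*}$. Therefore $L_w^*m=-GL_{w^*}$ for
$w\in W$, and hence for $w\in W_M$. For $v\in V$, lemma~\ref{lem:G} gives
$L_v^*m=-L_{v^*}=-L_v^*g_V^*$. This means that $(\Pi\otimes1)m=-g_V^*$, and the
formula for the compression of $G_2$ follows.

Since $G_2$ and $g_V^*g_V$ are selfadjoint, so is $\sigma$. It is also unitary, so
$\sigma^2=1$.
\qed

Proposition~\ref{pro:braiding}(3), with $T=g_V^*$, can now be written as
\be\label{eq:slide}
(\sigma\otimes1)(1\otimes g_V^*)=(1\otimes\sigma)(g_V^*\otimes1).
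\ee
Define the \textbf{rank} of $V$ by $\bldr=g_Vg_V^*=\sum_i(f_i|f_i)_L$. It lies in
the centre of $M$. More generally, for a morphism $T$ of $V^{\otimes k}$ let
$\tr(T)=\omega^*(T\otimes1)\omega$, where
$\omega:M\to V^{\otimes k}\otimes V^{\otimes k}$ is made of $k$ nested copies of
$g_V^*$. This map is positive, and it is faithful by (\ref{eq:zigzag}).

The symmetric group acts on $V^{\otimes k}$ through $\sigma$. By
(\ref{eq:slide}) and lemma~\ref{lem:twist} one has
$(1\otimes g_V)(\sigma\otimes1)(1\otimes g_V^*)=1$. So a permutation with $j$
cycles has $\tr$ equal to $\bldr^j$, and the antisymmetrizer $A_k$ satisfies
\be\label{eq:anti}
\tr(A_k)=\frac{\bldr(\bldr-1)\cdots(\bldr-k+1)}{k!}.
\ee

\begin{lmma}\label{lem:rank}
The spectrum of $\bldr$ consists of integers between $0$ and $n$. One has
$\bldr=n$ if and only if $G=\Pi$.
\end{lmma}
\prf
The right side of (\ref{eq:anti}) is nonnegative for all $k$, which forces the
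spectrum to consist of nonnegative integers. Let $p$ be a central projection of
$M$. Take the frame $f_i=\Pi e_i$, where $(e_i)$ is a right frame of $W$. By
lemma~\ref{lem:integral}(1),
\[
\oint L_p\Pi=\sum_i\langle f_i,pf_ih\rangle=\sum_i\langle f_i,phf_i\rangle
=\tau(ph\bldr).
\]
Lemma~\ref{lem:G} now gives $\tau(ph(n-\bldr))=\oint L_p(G-\Pi)\geq0$. Both
remaining assertions follow, since $\oint$ is faithful on morphisms.
\qed

\subsection{The Clifford relations}
For $w\in W_M$ put $c(w)=z^{1/4}wz^{1/4}\in N$, so that $[D,a]=-ic(da)$. We write
$c$ also for the morphism $V\otimes\cle\to\cle_M$, $v\otimes\xi\mapsto c(v)\xi$.
Since $c(v)^*=c(v^*)$, its adjoint is $c^*=(1\otimes c)(g_V^*\otimes1)$.

\begin{ppsn}\label{pro:clifford}
Let $c_2=c(1\otimes c):V\otimes V\otimes\cle\to\cle_M$. Then
$c_2((1+\sigma)\otimes1)=2g_V\otimes1$.
\end{ppsn}
\prf
The operator $D$ is of first order, and $D+ic\nabla^L$ is left linear. Hence
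$D\sim-ic\,\partial^L$. Put $\beta=(1\otimes\Pi)C(\nabla^R,D)$. By
proposition~\ref{pro:symbol} we also have
$D\sim\beta^*\partial^R\sim\beta^*\sigma_\cle\partial^L$. Therefore
$\beta=i\sigma_\cle c^*$.

The operator $B=1+D^2-\sum_jR_{u_j}\Delta R_{u_j}^*$ is in $OP^1$. By
(\ref{eq:laplace}),
\[
[B,L_a]\equiv-i\bigl(Dc(da)+c(da)D\bigr)-2(\nabla^L)^*L_{da}\qquad
\mbox{modulo }OP^0.
\]
Apply the map $T\mapsto n(1\otimes\Pi)E(\nabla^R\Lambda^{-2}T)$. The left side
becomes an inner derivation of $a$, because $\nabla^R\Lambda^{-2}$ commutes with
$L_a$ modulo $OP^{-2}$. By (\ref{eq:commute}), the right side becomes
\[
-i\bigl(\beta c(da)+(c(da)\otimes1)\beta\bigr)
-2(1\otimes\Pi)C(\nabla^R,\nabla^L)L_{da}.
\]
By lemma~\ref{lem:unique} and the formula for $\beta$, it follows that
\[
\sigma_\cle c^*c+(c\otimes1)(1\otimes\sigma_\cle)(1\otimes c^*)=2\sigma_\cle
\qquad\mbox{on }V\otimes\cle.
\]
Proposition~\ref{pro:braiding}, with $T=c$, gives
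$(c\otimes1)(1\otimes\sigma_\cle)=\sigma_\cle(1\otimes c)(\sigma\otimes1)$. So
\[
c^*c+(1\otimes c)(\sigma\otimes1)(1\otimes c^*)=2.
\]
Substitute the formula for $c^*$ and use (\ref{eq:slide}). The left side becomes
$(1\otimes S)(g_V^*\otimes1\otimes1)$ with $S=c_2((1+\sigma)\otimes1)$. By
(\ref{eq:zigzag}), the right side has the same form with $S=2g_V\otimes1$, and an
expression of this form determines $S$.
\qed

\subsection{Construction of the frame bundle}
Suppose that a compact group $K$ acts on an operator algebra $\clp$. For a finite
dimensional unitary representation $H$ of $K$, the space $(\clp\otimes H)^K$ is a
bimodule over $\clp^K$. The action is \textbf{free} if multiplication always
identifies $(\clp\otimes H)^K\otimes(\clp\otimes H')^K$ with
$(\clp\otimes H\otimes H')^K$. We use the following two known results.
\begin{enumerate}
\item[(a)] (Brauer; see \cite{LZ}.) The Brauer category with parameter $r$ is the
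linear tensor category generated by a crossing, a cap and a cup. Its relations
are those of the symmetric groups, together with (\ref{eq:zigzag}),
(\ref{eq:slide}), the relation of lemma~\ref{lem:twist}, their adjoints, and the
value $r$ for a closed loop. For a positive integer $r$, it maps onto the
$O(r)$-intertwiners between tensor powers of $\bbc^r$.
\item[(b)] (\cite{N}.) Every unitary tensor functor from the finite dimensional
unitary representations of $K$ to the $C^*$-correspondences over a unital
$C^*$-algebra $B$ is isomorphic to $H\mapsto(\clp\otimes H)^K$, for an action of
$K$ on a $C^*$-algebra $\clp$ with $\clp^K=B$.
\end{enumerate}

Let $p_r$ be the spectral projection of $\bldr$ for the eigenvalue $r$, and let
$\epsilon_1,\ldots,\epsilon_r$ be the standard basis of $\bbc^r$.

\begin{ppsn}\label{pro:frame}
There is a finite von Neumann algebra $\clp_r$ with a free action of $O(r)$ such
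that $\clp_r^{O(r)}=p_rM$ and $p_rV\cong(\clp_r\otimes\bbc^r)^{O(r)}$. Under this
isomorphism, $\sigma$ is the flip of $\bbc^r\otimes\bbc^r$, $g_V$ is the standard
bilinear form, and $(\sum v_j\otimes\epsilon_j)^*=\sum v_j^*\otimes\epsilon_j$.
\end{ppsn}
\prf
For $r=0$ take $\clp_0=p_0M$. Let $r>0$. The relations proved above give a
$*$-preserving tensor functor from the Brauer category to the tensor powers of
$p_rV$. Suppose that a morphism $T$ of the Brauer category acts as zero on the
tensor powers of $\bbc^r$. Then the scalar obtained by closing up the diagram
$T^*T$ is zero. Since $\tr$ is faithful, $T$ acts as zero on the tensor powers of
$p_rV$ too. By (a), the functor descends to the tensor powers of $\bbc^r$. These
contain all irreducible representations of $O(r)$, so it extends to a unitary
tensor functor on all representations. Now (b) gives a $C^*$-algebra with a free
action, for which $\sigma$ and $g_V$ are as stated. Comparing
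$(v^*|w)=g_V(v\otimes w)=\sum v_jw_j$ with $(v|w)=\sum v_j^*w_j$ gives the formula
for the involution.

Let $\tilde\tau$ be $\tau$ composed with averaging over $O(r)$. Let
$x,y\in p_rV^{\otimes k}$ belong to an irreducible subrepresentation
$H\subseteq(\bbc^r)^{\otimes k}$, and let $x_i,y_i$ be their components in an
orthonormal basis of $H$. By Schur orthogonality,
\[
\tilde\tau(x_i^*y_j)=\frac{\delta_{ij}}{\dim H}\langle x,y\rangle
=\frac{\delta_{ij}}{\dim H}\langle y^*,x^*\rangle=\tilde\tau(y_jx_i^*).
\]
For inequivalent representations both sides vanish. So $\tilde\tau$ is a faithful
invariant trace. Let $\clp_r$ be the weak closure in its GNS representation. The
bimodules $(\clp_r\otimes H)^{O(r)}$ are unchanged by this closure, because they
have finite frames over $p_rM$.
\qed

\begin{ppsn}\label{pro:full}
If the geometry is orientable or homogeneous, then $\bldr=n$.
\end{ppsn}
We postpone the proof to the next subsection and turn to the main theorem. Let
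$\Cl_r$ be the Clifford algebra with selfadjoint generators
$\gamma_1,\ldots,\gamma_r$ and relations
$\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$.

\begin{thm}\label{thm:main}
Let $(\cla,\clh,D,J)$ be a real geometry of dimension $n$. Then there are central
projections $p_r\in M$ with sum $1$, indexed by the integers $0\leq r\leq n$, and
for each $r$ there are
\begin{enumerate}
\item a free action of $O(r)$ on a finite von Neumann algebra $\clp_r$, with fixed
point algebra $p_rM$,
\item $*$-derivations $X_1^r,\ldots,X_r^r:\cla\to\clp_r$ transforming as a vector
under $O(r)$,
\item a $*$-homomorphism $c_r:(\clp_r\otimes\Cl_r)^{O(r)}\to N$ that is the
identity on $p_rM$,
\end{enumerate}
such that
\[
[D,a]=-i\sum_rc_r\Bigl(\sum_{j=1}^rX_j^r(a)\otimes\gamma_j\Bigr)+d_0(a),
\qquad a\in\cla,
\]
where $d_0:\cla\to N$ is an approximately inner derivation. No nonzero morphism
carries the derivation $\sum_jX_j^r\otimes\epsilon_j$ to an approximately inner
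one.

If the geometry is orientable or homogeneous, then $n$ is an integer and $p_n=1$.
In that case $D$ has the same symbol as the Dirac operator $D_0=-ic\,\partial^L$
of the Clifford module given by {\rm(3)}, in the sense that
\[
\oint\bigl|(D-D_0)\Lambda^{-1}\bigr|^2=0.
\]
\end{thm}
\prf
Part (1) is lemma~\ref{lem:rank} together with proposition~\ref{pro:frame}. Define
the derivations in (2) by $p_r\partial a=\sum_jX_j^r(a)\otimes\epsilon_j$. Taking
$O(r)$-invariants is exact. So $(\clp_r\otimes\Cl_r)^{O(r)}$ is the quotient of the
tensor algebra of $p_rV$ by the ideal generated by the range of $1+\sigma-2g_V$.
Proposition~\ref{pro:clifford} then shows that $c$ extends to the homomorphism in
(3). The formula for $[D,a]$ holds with $d_0(a)=-ic(da-\partial a)$, and the
assertion that follows it is lemma~\ref{lem:unique}.

In the orientable or homogeneous case, $\bldr=n$ by proposition~\ref{pro:full}.
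By lemma~\ref{lem:rank}, $n$ is an integer and $G=\Pi$. Hence
$T=(1-\Pi)d\Lambda^{-1}$ satisfies
\[
\oint T^*T=\frac1n\oint(1-\Pi)G=0.
\]
Since $D+ic\nabla^L$ is bounded, $(D-D_0)\Lambda^{-1}$ equals
$\sum_jB_jTR_{u_j}^*$ modulo compact operators, with $B_j$ bounded. The last
assertion follows from the trace property and the Cauchy--Schwarz inequality.
\qed

When $M$ is a factor, the tensor category generated by $V$ is of the kind that
occurs as the standard invariant of a subfactor. The next result says that only
groups occur.

\begin{crlre}\label{cor:factor}
Suppose that $M$ is a factor, and let $r\leq n$ be the rank of $V$. Then there is
a closed subgroup $K\subseteq O(r)$ such that the full tensor category of
$M$-bimodules generated by $V$ is equivalent to the representation category of
$K$, with $V$ corresponding to $\bbc^r$. The derivations $\cla\to\cla$ that lie in
$OP^1$ form, modulo approximately inner ones, a space of dimension at most
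$\dim(\bbc^r)^K$.
\end{crlre}
\prf
Let $\eta\in V^{\otimes k}$ commute with $M$. Since $\sigma$ is the flip,
equation~(\ref{eq:central}) says that the components of $\eta$ commute with those
of every $v\in V$. So they lie in the centre $Z$ of $\clp_r$. The group $O(r)$ acts
ergodically on $Z$, and hence $Z=L_\infty(O(r)/K)$ for a closed subgroup $K$.
Therefore, by (\ref{eq:zigzag}), the morphisms $V^{\otimes k}\to V^{\otimes l}$ form
the space
\[
\bigl(Z\otimes\mathrm{Hom}((\bbc^r)^{\otimes k},(\bbc^r)^{\otimes l})\bigr)^{O(r)}.
\]
Evaluation at the base point identifies this space with the $K$-intertwiners,
compatibly with composition and tensor products. Finally, by
proposition~\ref{pro:symbol}, a derivation in $OP^1$ is equivalent to $T\partial$
for some morphism $T:V\to M$.
\qed

\begin{rmrk}\rm
The frame bundle is constructed as a von Neumann algebra. We do not claim that
$\Pi$ preserves $W$, or that the derivations $X_j^r$ extend from $\cla$ to
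$\clp_r$. Thus theorem~\ref{thm:main} reconstructs the infinitesimal structure
almost everywhere, and for commutative $\cla$ it does not replace the construction
of charts in \cite{C13}. We also do not know whether $\bldr<n$ can occur for a
geometry that is neither orientable nor homogeneous.
\end{rmrk}

\subsection{The rank}
This subsection contains the proof of proposition~\ref{pro:full}, one case at a
time.

\begin{lmma}\label{lem:orientable}
If the geometry is orientable, then $\bldr=n$.
\end{lmma}
\prf
Let $p=\sum_{r<n}p_r$. By (\ref{eq:anti}), the antisymmetrizer $A_n$ vanishes on
$pV^{\otimes n}$. Let $\kappa=\sum a_0\otimes\cdots\otimes a_n$ be a Hochschild
cycle, and let $y\in pW_M^{\otimes n}$ commute with $M$. The functional
\[
\psi\longmapsto\Bigl\langle y,\sum a_0\psi(a_1,\ldots,a_n)\Bigr\rangle
\]
on $n$-cochains with values in $W_M^{\otimes n}$ vanishes on coboundaries. So it
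vanishes on their pointwise weak limits, which we call negligible. The cup product
of a cocycle and a negligible cochain, in either order, is negligible. In
particular $d\cup\cdots\cup d-\partial\cup\cdots\cup\partial$ is negligible.

Next, the map $Q_V=(\Pi\otimes\Pi)Q$ satisfies
\[
Q_V(ab)-Q_V(a)b-aQ_V(b)=\partial a\otimes\partial b+(\Pi\otimes1)[\partial^R,L_a]db.
\]
Here $[\partial^R,L_a]=\sigma_WL_{\partial a}+\lim_\alpha[S_\alpha,L_a]$ with
$S_\alpha$ right linear, and $(a,b)\mapsto[S_\alpha,L_a]db$ is the coboundary of
$-S_\alpha d$. Hence $(1+\sigma)(\partial\cup\partial)$ is negligible. It follows
that the $n$-fold product $\partial\cup\cdots\cup\partial$ equals its
antisymmetrization modulo negligible cochains. Therefore
\be\label{eq:vanish}
\Bigl\langle y,\sum a_0\,da_1\otimes\cdots\otimes da_n\Bigr\rangle=0.
\ee

For $b\in\cla$, the element $E(p\gamma b^\circ)\in pN$ commutes with $M$. By
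lemma~\ref{lem:integral}, the functional
\[
w_1\otimes\cdots\otimes w_n\longmapsto\oint p\gamma b^\circ c(w_1)\cdots c(w_n)
=\oint E(p\gamma b^\circ)c(w_1)\cdots c(w_n)
\]
is then of the form $\langle y,\cdot\rangle$ with $y$ as above. So
(\ref{eq:vanish}) gives $\oint p\gamma b^\circ\pi(\kappa)=0$. Summing over the
cycles in the orientability condition, we get $\tau(p)=\oint p\gamma^2=0$.
\qed

\begin{lmma}\label{lem:homogeneous}
If the geometry is homogeneous, then $\bldr=n$.
\end{lmma}
\prf
Let $\alpha$ be the action on $N$, let $\varphi$ be the Haar state of $\bbg$, and
let $S$ be the antipode. Since $\bbg$ is of Kac type, $\varphi$ is a trace,
$S^2=\id$, and $\Tr$ is invariant under conjugation by $U$. So the trace $\oint$ on
$N$ is $\alpha$-invariant. By lemma~\ref{lem:integral} it equals
$\tau_W(h^\circ\,\cdot)$, and $h^\circ$ lies in the centre of $N$.

The algebra $N^\alpha$ is finite dimensional. Indeed, the $\oint$-preserving
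expectation $E_M:N\to M$ is equivariant, so it sends $N^\alpha$ to the scalars. As
$N$ has a finite frame over $M$, one has $\|x\|^2\leq C\|E_M(x^*x)\|$ on $N$. Thus
the norm of the von Neumann algebra $N^\alpha$ is equivalent to a Hilbert space
norm.

For a $\bbg$-finite element $x$, write $\alpha(x)=x_{(0)}\otimes x_{(1)}$. For a
linear map $\phi$ from the $\bbg$-finite elements of $M$ or $N$ into $N$, define
its average by
\[
\overline\phi(x)=(\id\otimes\varphi)
\bigl(\alpha(\phi(x_{(0)}))(1\otimes Sx_{(1)})\bigr).
\]
Averaging is continuous for pointwise weak convergence. Because $\varphi$ is a
trace and $S^2=\id$, it takes $\cla_0$-bimodule maps to $\cla_0$-bimodule maps. For
the same reason it takes $[w,\cdot]$ to $[\overline w,\cdot]$, where
$\overline w=(\id\otimes\varphi)\alpha(w)\in N^\alpha$. On bounded operators on
$L_2(N,\oint)$, it is the faithful conditional expectation onto the commutant of
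the representation of $\bbg$.

The morphism $T=(h^\circ)^{-1}(1-\Pi)$ of $N$ is positive on $L_2(N,\oint)$.
Multiplication by $z$ on either side commutes with all morphisms, so
$a\mapsto T[D,a]$ is approximately inner. Its average is
$a\mapsto\overline T[D,a]$, since $D$ commutes with $U$. On $\cla_0$ this average is
a limit of inner derivations implemented by elements of $N^\alpha$. These form a
finite dimensional space, so the average is inner on $\cla_0$, and by density on
$\cla$.

Therefore $\overline Td$ is bounded on $L_2M$, the operator
$\overline Td\Lambda^{-2}d^*$ is compact, and $\overline TG=0$. The projection $q$
onto the kernel of $\overline T$ is invariant, so
$\overline{qTq}=q\overline Tq=0$, and $Tq=0$ by faithfulness. Hence $TG=0$. This
says that $G=\Pi$, and lemma~\ref{lem:rank} gives $\bldr=n$.
\qed

Lemmas~\ref{lem:orientable} and~\ref{lem:homogeneous} together prove
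proposition~\ref{pro:full}.

\begin{thebibliography}{99}
\bibitem{BM} E. J. Beggs and S. Majid, \emph{Quantum Riemannian geometry},
Springer, 2020.
\bibitem{BGM} J. Bhowmick, D. Goswami and S. Mukhopadhyay, Levi-Civita connections
for a class of spectral triples, \emph{Lett. Math. Phys.} 110 (2020), 835--884.
\bibitem{Ca12} B. \'Ca\'ci\'c, A reconstruction theorem for almost-commutative
spectral triples, \emph{Lett. Math. Phys.} 100 (2012), 181--202.
\bibitem{Ca15} B. \'Ca\'ci\'c, A reconstruction theorem for Connes--Landi
deformations of commutative spectral triples, \emph{J. Geom. Phys.} 98 (2015),
82--109.
\bibitem{CPS} A. Carey, J. Phillips and F. Sukochev, Spectral flow and Dixmier
traces, \emph{Adv. Math.} 173 (2003), 68--113.
\bibitem{CP03} P. S. Chakraborty and A. Pal, Equivariant spectral triples on the
quantum $SU(2)$ group, \emph{K-Theory} 28 (2003), 107--126.
\bibitem{CP08} P. S. Chakraborty and A. Pal, Characterization of
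$SU_q(\ell+1)$-equivariant spectral triples for the odd dimensional quantum
spheres, \emph{J. Reine Angew. Math.} 623 (2008), 25--42.
\bibitem{CS} F. Cipriani and J.-L. Sauvageot, Derivations as square roots of
Dirichlet forms, \emph{J. Funct. Anal.} 201 (2003), 78--120.
\bibitem{C89} A. Connes, Compact metric spaces, Fredholm modules, and
hyperfiniteness, \emph{Ergodic Theory Dynam. Systems} 9 (1989), 207--220.
\bibitem{C96} A. Connes, Gravity coupled with matter and the foundation of
non-commutative geometry, \emph{Comm. Math. Phys.} 182 (1996), 155--176.
\bibitem{C04} A. Connes, Cyclic cohomology, quantum group symmetries and the local
index formula for $SU_q(2)$, \emph{J. Inst. Math. Jussieu} 3 (2004), 17--68.
\bibitem{C13} A. Connes, On the spectral characterization of manifolds,
\emph{J. Noncommut. Geom.} 7 (2013), 1--82.
\bibitem{CL} A. Connes and G. Landi, Noncommutative manifolds, the instanton
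algebra and isospectral deformations, \emph{Comm. Math. Phys.} 221 (2001),
141--159.
\bibitem{CM} A. Connes and H. Moscovici, The local index formula in noncommutative
geometry, \emph{Geom. Funct. Anal.} 5 (1995), 174--243.
\bibitem{DLSSV} L. D\c{a}browski, G. Landi, A. Sitarz, W. van Suijlekom and
J. C. V\'arilly, The Dirac operator on $SU_q(2)$, \emph{Comm. Math. Phys.} 259
(2005), 729--759.
\bibitem{DS} L. D\c{a}browski and A. Sitarz, Dirac operator on the standard
Podle\'s quantum sphere, \emph{Banach Center Publ.} 61 (2003), 49--58.
\bibitem{DHR} S. Doplicher, R. Haag and J. E. Roberts, Local observables and
particle statistics I, \emph{Comm. Math. Phys.} 23 (1971), 199--230.
\bibitem{DM} M. Dubois-Violette and T. Masson, On the first-order operators in
bimodules, \emph{Lett. Math. Phys.} 37 (1996), 467--474.
\bibitem{Ha} E. Hawkins, Noncommutative rigidity, \emph{Comm. Math. Phys.} 246
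(2004), 211--235.
\bibitem{Hg} N. Higson, The residue index theorem of Connes and Moscovici, in
\emph{Surveys in noncommutative geometry}, Clay Math. Proc. 6 (2006), 71--126.
\bibitem{Hi} M. Hino, Upper estimate of martingale dimension for self-similar
fractals, \emph{Probab. Theory Related Fields} 156 (2013), 739--793.
\bibitem{LZ} G. I. Lehrer and R. B. Zhang, The Brauer category and invariant
theory, \emph{J. Eur. Math. Soc.} 17 (2015), 2311--2351.
\bibitem{LRV} S. Lord, A. Rennie and J. C. V\'arilly, Riemannian manifolds in
noncommutative geometry, \emph{J. Geom. Phys.} 62 (2012), 1611--1638.
\bibitem{N} S. Neshveyev, Duality theory for nonergodic actions,
\emph{M\"unster J. Math.} 7 (2014), 413--437.
\bibitem{NT05} S. Neshveyev and L. Tuset, A local index formula for the quantum
sphere, \emph{Comm. Math. Phys.} 254 (2005), 323--341.
\bibitem{NT10} S. Neshveyev and L. Tuset, The Dirac operator on compact quantum
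groups, \emph{J. Reine Angew. Math.} 641 (2010), 1--20.
\bibitem{PS} A. Pal and S. Sundar, Regularity and dimension spectrum of the
equivariant spectral triple for the odd dimensional quantum spheres,
\emph{J. Noncommut. Geom.} 4 (2010), 389--439; arXiv:0811.3810.
\bibitem{W} S. L. Woronowicz, Differential calculus on compact matrix pseudogroups
(quantum groups), \emph{Comm. Math. Phys.} 122 (1989), 125--170.
\end{thebibliography}

\end{document}
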